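# Lamellar Ground State in Laser Induced Melting and Block Copolymers

Claude

*Autonomous unpublished manuscript*

**Abstract.** The static solid-melt patterns of a laser heated film are critical points of the Ohta-Kawasaki free energy of block copolymers. We prove that, for the quartic double well at symmetric composition, the ground state is a set of straight lamellae. The result holds in every dimension and for every coupling below onset, from weak to strong segregation. The profile and its wavelength are unique. Earlier proofs for this energy apply in one dimension or to infinitely sharp interfaces. We write the excess free energy of an arbitrary pattern as a divergence plus nonnegative terms, one of which is an elastic energy of the director field. It follows that, at large latent heat, the selected lamellae have no linear instability at any wavevector.

## I. Introduction

A semiconductor film under a laser beam can break up into molten and solid stripes, because the melt reflects more light than the solid. Yeung and Desai [1] modelled this process with an order parameter coupled to the temperature. They showed that the static states are those of the block copolymer free energy [2]. They took parallel stripes to be the lowest state, computed the best wavelength by expansions near and far from onset, and identified it with the threshold of the zig-zag instability. Their simulations, however, froze into disordered patterns far from onset. Neither an expansion among stripes nor a long wavelength analysis excludes a curved or branched pattern of lower free energy.

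In one dimension, periodicity of minimisers was established in various regimes by Müller, by Ren and Wei, and by Giuliani, Lebowitz and Lieb [3]. In higher dimensions, the energy of a minimiser is known to be evenly distributed [4]. Sharp stripes were shown to be optimal in thin domains or for weak repulsion [5]. Diffuse stripes were shown to be optimal for different, anisotropic functionals with small parameters [6].

The closest work is that of Reggiani. He proved that symmetric lamellae minimise the *sharp interface* energy, in which the order parameter is $\pm1$, first in dimensions two to seven [7] and then in every dimension [8]. He also treated screening and slightly asymmetric composition. These results describe the limit of infinitely strong segregation. They do not determine the minimisers of the model of Ref. [1] at any nonzero coupling.

In this paper we determine them at every coupling. We use a calibration directed along the field generated by the pattern itself, with a second divergence to remove an indefinite curvature term. For sharp interfaces this scheme is due to Ref. [8]. Hamilton-Jacobi subsolutions and the saddle-splay identity of liquid crystals, which we also use, are classical. The new ingredients are a calibration polynomial in the order parameter and a set of maximum principles for the lamellar profile. These control the calibration without a small parameter or an explicit solution.

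In Section II we state the model and the theorem. In Section III we construct the calibration and deduce the theorem. Section IV gives the consequences for wavelength selection and stability. The estimates are proved in Appendices A and B.

## II. Model Equations

At symmetric composition and with the quartic well, the rescaled equations of Ref. [1] are

$$\partial_t\phi=\phi-\phi^3+\nabla^2\phi+u,\qquad \partial_tu=D\nabla^2u-\ell\,\partial_t\phi-r_0\phi .\tag{2.1}$$

Here $\phi$ is the order parameter, $u$ the reduced temperature and $\ell$ the latent heat. With $B=r_0/D$, the static states are the critical points of $\mathcal F[\phi]=\langle\mathcal L\rangle$, where

$$\mathcal L=\tfrac12|\nabla\phi|^2+f(\phi)+\tfrac B2|\nabla v|^2,\qquad \nabla^2v=\phi,\qquad f(\phi)=\tfrac14\phi^4-\tfrac12\phi^2 .\tag{2.2}$$

The brackets denote the average over a flat torus, and $\phi\in H^1\cap L^4$ has zero mean. For $B\ge1/4$ the quadratic part of $\mathcal F$ is nonnegative and the minimiser is $\phi=0$. We write $r=|\nabla v|$ and, where $r>0$, define the director $\mathbf n=\nabla v/r$.

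**Theorem.** *Let $0<B<1/4$. There are a number $E<0$ and a periodic function $\phi_*$ of one variable, depending only on $B$, such that on every flat torus of every dimension*

$$\mathcal F[\phi]\ge E .\tag{2.3}$$

*Equality holds if and only if $\phi(\mathbf x)=\phi_*(\mathbf n_0\cdot\mathbf x+\mathrm{const})$ for a constant unit vector $\mathbf n_0$. Moreover, there is a continuous function $K$, depending only on $B$ and positive for $r>0$, such that every smooth $\phi$ obeys*

$$\mathcal F[\phi]-E\ge\big\langle K(r,\phi)\,|\nabla\mathbf n|^2\big\rangle .\tag{2.4}$$

The integrand in (2.4) is taken to be zero where $r=0$.

## III. Energy Minimisation

### A. The optimal lamella

In Appendix A we construct an analytic profile $\phi_*$ of wavelength $\lambda^*=4x_0$ and energy density $E<0$. It is even about $0$, odd about $x_0$ and positive on $[0,x_0)$. On this quarter period,

$$\phi_{xx}=\phi^3-\phi-u,\qquad u_x=Br,\qquad r_x=\phi,\qquad r(0)=u(x_0)=0,\tag{3.1}$$

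$$\tfrac12\phi_x^2+u\phi=f(\phi)+\tfrac B2r^2-E,\qquad \int_0^{x_0}(Br^2-\phi_x^2)\,dx=0 .\tag{3.2}$$

We use $r\in[0,a]$, with $a=r(x_0)$, as the independent variable. A prime denotes $d/dr$. Define

$$\rho=\phi^2,\qquad q=-\phi_x,\qquad \nu=-u/\phi>0,\qquad \omega=1-\rho-\nu,$$

$$\gamma=\frac1{2\phi^3}\int_0^x\rho\,(\nu-\omega)\,dx,\qquad \sigma=q+2\rho\gamma,\qquad g=q+3\rho\gamma,\qquad h=\sigma-r\nu .$$

By (3.2) the integral in $\gamma$ vanishes at $x_0$, and $q(a)^2=Ba^2-2E>0$. All these functions are therefore analytic and even about $x_0$, hence analytic in $r$ on $[0,a]$. In $r$, the functions $\rho,\nu,\omega$ are even and the others are odd. They satisfy

$$\rho'=-2q,\quad q'=\omega,\quad \rho\nu'=q\nu-Br,\quad 2\rho\gamma'=6q\gamma+\nu-\omega,\quad g'=\nu+\rho\gamma' .\tag{3.3}$$

### B. Decomposition of the free energy

Now let $\phi$ be any smooth pattern. Put $\mathcal K=\nabla\cdot\mathbf n$ and $\mathbf b=(\mathbf n\cdot\nabla)\mathbf n$. Since $r\mathbf n$ is a gradient with divergence $\phi$,

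$$\nabla r=(\phi-r\mathcal K)\mathbf n+r\mathbf b,\qquad \nabla\cdot(\mathcal K\mathbf n-\mathbf b)=\mathcal K^2+|\mathbf b|^2-|\nabla\mathbf n|^2 .$$

For functions $S(r,\phi)$ and $K(r,\phi)$, let $\boldsymbol\Xi=S\mathbf n+K(\mathcal K\mathbf n-\mathbf b)$. Expanding the divergence and completing the square gives

$$\mathcal L-E-\nabla\cdot\boldsymbol\Xi=\tfrac12\big|\nabla\phi-(S_\phi+\mathcal KK_\phi)\mathbf n+K_\phi\mathbf b\big|^2+R|\mathbf b|^2+K|\nabla\mathbf n|^2+\mathcal Q .\tag{3.4}$$

Here $\mathcal Q=\Sigma-\mathcal KX+\mathcal K^2R$, with

$$\Sigma=f+\tfrac B2r^2-E-\phi S_r-\tfrac12S_\phi^2,$$

$$X=\phi K_r+K_\phi S_\phi+S-rS_r,\qquad R=rK_r-K-\tfrac12K_\phi^2 .$$

The dimension does not appear. It remains to choose $S$ and $K$ so that $R$, $K$ and $\mathcal Q$ are nonnegative.

### C. The calibration

For $|\phi|\le1$ we take

$$S=-g(r)\,\phi+\gamma(r)\,\phi^3,\qquad K=K_0(r)-c(r)\,\phi^2 .\tag{3.5}$$

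For $|\phi|>1$ both functions keep their values at $\phi=\pm1$. On $[0,a]$ the two new coefficients are defined by

$$c'+6\gamma c=\gamma h/\sigma,\qquad c(0)=0,\qquad K_0=c\rho+\int_0^rh\,dr .\tag{3.6}$$

We also set

$$b=\tfrac14-\tfrac92\gamma^2,\qquad A=b-\gamma',\qquad \chi=\gamma-r\gamma'-c'-6\gamma c .$$

With this choice $\Sigma$ is quadratic in $\phi^2$, with leading coefficient $A$. By (3.2) and (3.3) it has a double zero at $\phi^2=\rho$. Substituting (3.6) into $X$, we obtain for $r\le a$ and $|\phi|\le1$

$$\Sigma=A(\phi^2-\rho)^2,\qquad X=\chi\,\phi\,(\phi^2-\rho).\tag{3.7}$$

**Proposition.** *The coefficients $g,\gamma,c,K_0$ have continuous extensions that are $C^1$ on $[a,\infty)$. With $\rho=0$ for $r>a$, Eq. (3.7) remains true there, with "$\ge$" in its first part. For all $r>0$,*

$$A\ge0,\qquad g'\ge\gamma',\qquad R(r,0)>0,\qquad \mathcal M\equiv R(r,1)-\frac{\chi^2}{4A}-\frac14K_r(r,1)^2>0 .\tag{3.8}$$

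*For $r<a$ one has $A>0$. Where $A=0$, also $\chi=0$, and the quotient is read as zero.*

Values at $\phi=1$ are limits from below. The Proposition is proved in Appendix B.

### D. Lower bound and uniqueness

For $|\phi|\le1$, Eq. (3.7) gives

$$\mathcal Q\ge A\Big(\phi^2-\rho-\frac{\chi\mathcal K\phi}{2A}\Big)^2+\mathcal K^2\Big(R-\frac{\chi^2\phi^2}{4A}\Big).\tag{3.9}$$

The last bracket is affine in $\phi^2$ and positive at both ends, by (3.8). Thus $\mathcal Q\ge0$ and $R>0$. Since $r^2(K/r)_r\ge R$ and $K=O(r^4)$, we also have $K>0$.

For $\phi>1$, $R$ is at least $R(r,1)$, and

$$\mathcal Q=\Big[\mathcal Q+\tfrac12(S_\phi+\mathcal KK_\phi)^2\Big]_{\phi=1}+f(\phi)-f(1)+(\phi-1)(g'-\gamma'-\mathcal KK_r).$$

The bracket is at least $\mathcal K^2K_r^2/4$, while $f(\phi)-f(1)>(\phi-1)^2$. Hence $\mathcal Q>0$. The case $\phi<-1$ is symmetric.

The field $\boldsymbol\Xi=(S/r)\nabla v+(K/r^2)(\phi\nabla v-\nabla\nabla v\cdot\nabla v)$ is Lipschitz, so its divergence averages to zero. Equation (3.4) holds almost everywhere on $\{r>0\}$. On $\{r=a\}$ and $\{|\phi|=1\}$ either one-sided derivative may be used, because the gradient of a function vanishes almost everywhere on a level set. For the same reason, $\mathcal L$ and $\nabla\cdot\boldsymbol\Xi$ vanish almost everywhere on $\{r=0\}$, where $\mathcal L-E>0$. Averaging gives (2.4), and mollification gives (2.3) for all $\phi$.

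Suppose that $\mathcal F[\phi]=E$. Then $\phi$ is a minimiser and solves the elliptic Euler-Lagrange system. The absorbing cubic term makes it bounded, so it is smooth. Smooth solutions of analytic elliptic systems are real analytic [9].

The open set $\{0<r<a\}$ is not empty, since $r$ vanishes at a maximum of $v$ but not identically. On this set every term on the right of (3.4) vanishes. Therefore $|\phi|\le1$, $\nabla\mathbf n=0$ and, by (3.9), $\phi^2=\rho(r)$. In a small ball, $r$ then depends on one coordinate $x$ and solves $r_x=\pm\sqrt{\rho(r)}$. So $\phi$ is a translate of $\phi_*$ in that ball, and by analyticity everywhere. This proves the Theorem.

## IV. Stability Analysis

### A. Selected length-scale

Whenever lamellae of wavelength $\lambda^*$ fit the torus, they are its only minimisers. A small dilation makes them fit any large cube, so $E$ is also the ground state energy density of the infinite system.

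In our variables the transverse phase diffusion coefficient of Ref. [1] is $k^{-2}\langle\phi_x^2-Br^2\rangle$. By (3.2) it vanishes at $k^*=2\pi/\lambda^*$. The marginal stability criterion of Ref. [1] is thus obeyed by the true ground state at every $B$.

The bound (2.3) also holds in any bounded smooth convex container with zero normal derivative of $v$. There the outward flux of $\boldsymbol\Xi$ is $K$ times the normal curvature of the wall along $\mathbf n$, which is nonnegative.

### B. Perturbations of arbitrary wavevector

For large $\ell$, Eq. (2.1) reduces to the conserved gradient flow of $\mathcal F$ [1]. The profile $\phi_*$ minimises $\mathcal F$ over any number of periods and any transverse size. Its second variation is therefore nonnegative for a dense set of Bloch wavevectors, and by continuity for all of them. In this limit the selected lamellae have no exponentially growing mode, whatever its direction or wavelength.

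## V. Summary

We have shown that straight lamellae are the unique ground state of the symmetric Ohta-Kawasaki free energy with diffuse interfaces, for all $0<B<1/4$ and in all dimensions. Any pattern with a nonuniform director pays the elastic energy (2.4). The disordered states seen after deep quenches are therefore not ground states.

The proof uses the quartic form of $f$ and the equal fractions of the two phases. It does not cover asymmetric composition or the time-dependent states at small latent heat.

## Appendix A: Static Solutions

### 1. Existence

Let $E$ be the infimum of $x_0^{-1}\int_0^{x_0}\mathcal L\,dx$ over $x_0>0$ and $\phi\ge0$, with $\phi(x_0)=0$ and $r=\int_0^x\phi$. A small cosine of wavenumber $B^{1/4}$ shows that $E<0$.

Negative energy requires $x_0>\pi/2$, by the Poincaré inequality. Also $\mathcal L\ge0$ where $r\ge(2B)^{-1/2}$, and $\mathcal L\ge-\phi$ everywhere. Hence $\int\mathcal L\,dx\ge-(2B)^{-1/2}$, which bounds $x_0$ along a minimising sequence. The direct method gives a minimiser.

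Suppose $\phi(x_1)=0$ with $0<x_1<x_0$. Both pieces are admissible once $r(x_1)$ is subtracted from $r$ on the second. So $\int(\mathcal L-E)\,dx\ge0$ on each. The inequality is strict on the first piece if $r(x_1)=0$, and on the second otherwise. This contradicts minimality.

Thus (3.1) holds. Stationarity under dilation gives the integral identity in (3.2). The quantity $f+\frac B2r^2-\frac12\phi_x^2-u\phi$ is constant, and that identity shows its mean to be $E$. Nonnegative variations give $\phi_x(0)\le0$, so $\phi(0)=0$ would force $\phi_x(0)=0$ and $E=0$. Hence $\phi(0)>0$ and $\phi_x(0)=0$. Reflection produces $\phi_*$.

### 2. Shape of the profile

A dot denotes $r^{-1}d/dr$. Define

$$z=\frac qr,\quad m=-\dot\nu,\quad y=2z+m,\quad n=-\frac{\nu'}\nu,\quad \delta=-\frac{m'}m,\quad \mu=\frac B\nu,\quad \Gamma=\frac\gamma r,\quad N=\nu(3\gamma-n).$$

Equation (3.3) and its derivatives give

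$$\rho m=B-z\nu,\qquad \rho\dot m=3zm-\nu\dot z,\qquad \omega=z+r^2\dot z,\qquad y=3\dot z+r^2\ddot z,\tag{A1}$$

$$\begin{gathered}\rho y=B+(2\rho-\nu)z,\qquad \rho\dot y=(2\rho-\nu)\dot z+3zm,\\ \rho\ddot y=5z\dot y+(2\rho-\nu)\ddot z-(10z-4m)\dot z,\end{gathered}\tag{A2}$$

$$\sigma'=\nu+2q\gamma,\quad h'=r^2m+2q\gamma,\quad (\phi h)_x=r^2(B-z^2),\quad 2\rho\gamma=h+r(\nu-z),\tag{A3}$$

$$\rho\gamma''=5q\gamma'+3\omega\gamma-rm-q=(5q-6\rho\gamma)\gamma'-4qb+N,\tag{A4}$$

$$-\rho\gamma'''+7q\gamma''+(8\omega+2\rho)\gamma'=\nu(1-3\gamma n-n\delta)+m .\tag{A5}$$

We use the following fact repeatedly.

**Comparison rule.** *Let $\rho\psi'\ge j\psi$ wherever $\psi>0$ on $[r_1,a]$, with $j$ continuous and $j(a)>0$. Then $\psi\le0$ on $[r_1,a]$.*

Indeed, a positive value would persist to the right and increase near $a$. This is incompatible with $\rho(a)=0$.

**Lemma 1.** *We have $z'\ge0$, $m>0$ and $\rho<1$. On $(0,a]$, both $h$ and $\gamma$ are positive.*

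*Proof.* The first integral (3.2) reads

$$\rho\left(\nu-\tfrac12+\tfrac14\rho\right)=\tfrac12r^2(z^2-B)+E .\tag{A6}$$

A maximum of $\nu$ with value at least $1/2$ would have $r>0$ and $z^2>B$. There $\rho m=0$, so $\nu=B/z<1/2$, a contradiction. Hence $\nu<1/2$.

Suppose $\dot z$ has a minimum $-\eta<0$ at $r_1$. Then $y(r_1)\le-3\eta$, and $(2\rho-\nu)z<0$ by (A2). There are two cases.

- Let $z<0$ and $2\rho>\nu$. While $\dot z<0$, the function $\rho$ increases and $\nu,z$ decrease. So $y$ stays negative, and $(r^3\dot z)'=r^2y$ keeps $\dot z$ negative. This contradicts $z(a)>0$.
- Let $z>0$ and $\rho<\nu/2<1/4$. Then $z\ge\omega>1/4$ at $r_1$, and the bounds $\rho<1/4$, $\omega>1/4$, $z>1/4$ persist. The function $\psi=-m-\eta$ is positive at $r_1$ and obeys $\rho\dot\psi\ge\frac34\psi$ where positive. This violates the comparison rule.

Thus $z'\ge0$. By (3.2) and $z(a)^2>B$, the analytic function $z$ is not constant. So $\phi^3m=\int_r^a\phi\nu z'\,dr>0$ for $r<a$. Since $y>0$ where $z\ge0$, we have $\dot z(a)>0$ and hence $m(a)>0$.

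The set $\{z<0\}$ is an interval $[0,r_*)$, on which the profile has a central dip. We put $r_*=0$ if it is empty. The maximum of $\rho$ is at $r_*$, where $\omega\ge0$, so $\rho<1$. If there is a dip, then $\omega(0)<0$, and (A6) gives

$$\rho\ge\rho(0)>\tfrac23\quad\text{on }[0,r_*],\qquad \nu(0)<\tfrac13 .\tag{A7}$$

Then $y(0)\ge0$ implies $|z(0)|<B$. In all cases $B-z^2$ changes sign exactly once, from positive to negative. By (A3) and (3.2), $h>0$; at $a$ this follows from $qh=q^2-Ba^2$.

Where $z\le\nu$, (A3) gives $\gamma>0$. On the remaining interval $\omega>\nu$, and we integrate the definition of $\gamma$ back from $x_0$. ∎

**Lemma 2.** *We have $n\le2\gamma$, $b>0$ and $\gamma'\le\frac45b$. In particular $\Gamma\le1/5$ and $N\ge\gamma\nu$.*

*Proof.* Let $\psi=\rho\nu(n-2\gamma)=r(B-\nu^2)-h\nu$. Then

$$\rho\psi'=q\psi+\rho\,(2\rho\gamma n\nu+B-\nu^2).$$

Since $\psi>0$ implies $\nu^2<B$, the comparison rule gives $n\le2\gamma$. In particular $\gamma'(0)>0$.

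For a constant $M$, let $\Theta=Mq-\omega+\nu=2\rho\gamma'+q(M-6\gamma)$. Then $\Theta(0)>0$ and

$$\Theta'+M\Theta=(M^2-2)q+\nu(M-2n).$$

Suppose there is no dip and $M=\max6\gamma\ge\sqrt2$. Then $\Theta>0$ everywhere, although it vanishes at the maximum of $\gamma$. So $b>0$ in this case.

If there is a dip, use $(\omega-\sqrt2q)'+\sqrt2(\omega-\sqrt2q)=-\nu'$. It gives $\omega-\sqrt2q\le\nu(0)-\nu$, and so $\sqrt2q\ge\frac23-\rho$. Where $n>1/\sqrt2$,

$$\rho n'=n(\rho n+3q)+\mu-\omega\ge\sqrt2(1-\rho)\big(n-1/\sqrt2\big).$$

Hence $n\le1/\sqrt2$, and $\Theta>0$ for $M=\sqrt2$. Integrating $[\phi^3(6\gamma-\sqrt2)]'=3\phi\Theta$ back from $a$ gives $b>0$.

Finally, by (A4), $\beta=\gamma'/b$ satisfies

$$\rho\beta'=q(5\beta-4)+3\rho\gamma\beta(3\beta-2)+N/b .\tag{A8}$$

The comparison rule gives $\beta\le4/5$. ∎

**Lemma 3.** *On $[r_*,a]$ we have $z'\le3n\mu$ and $\delta\le3n$. Everywhere, $\delta\ge0$ and $\gamma'>0$.*

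*Proof.* We first show that $\ddot z\ge0$ on $[r_*,a]$. In a dip $m\ge B$, so $Br^2\le2(\nu(0)-\nu)$. By (A7),

$$\Big(\frac{Br^3}{3\rho}-r^3\dot z\Big)'=\frac{r^2z}{\rho^2}\Big[\tfrac23Br^2-\rho(2\rho-\nu)\Big]\ge0 .$$

Thus $3\dot z\le B/\rho=y$ at $r_*$, which means $\ddot z(r_*)\ge0$.

With or without a dip, a minimum $-\eta<0$ of $\ddot z$ on $[r_*,a]$ therefore has $\dot y=5\ddot z+r^2\dddot z\le-5\eta$. Wherever $\dot y<0$ in this interval, $\nu>2\rho$. There $z\ge\nu-2\rho\Gamma\ge\frac45\nu$ and $m\le2\Gamma\nu\le z/2$. By (A2), $\psi=-\dot y-\eta$ obeys $\rho\dot\psi\ge5z\psi$ where positive. This violates the comparison rule.

Next, $\psi=\dot z-3\dot\mu$ obeys

$$\rho\dot\psi=3\mu\psi+\rho\ddot z+3\dot\mu(\mu-z),\qquad \mu-z=\rho m/\nu\ge0 .$$

So $\psi\le0$, which is $z'\le3n\mu$. By (A1) this gives $\delta\le3n$.

Differentiating (A1) yields

$$r^2\rho\ddot m+\big[(3+4rn)\rho-5r^2z\big]\dot m=zm\Big(9+12rn-\frac{2\nu}m-\frac\nu z\Big).$$

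On a maximal interval where $\dot m>0$, we have $z>0$, and the last bracket increases strictly. But the left side is nonnegative at the left end and nonpositive at the right end. No such interval exists, so $\delta\ge0$.

At a first zero of $\gamma'$ in $(0,r_*]$, (A4) would give $\gamma''>0$, which is impossible. On $[r_*,a]$ the right side of (A5) is at least $4b\nu+m>0$. This excludes a nonpositive minimum of $\gamma'$. ∎

### 3. Rescaled variables

On $(0,a]$ let $\mathcal D=r\,d/dr$ and

$$s=\frac h\sigma,\quad e=1-s=\frac{r\nu}\sigma,\quad w=\frac{r\gamma'}\gamma,\quad \zeta=1-w,\quad \Delta=e-w=\zeta-s,\quad \alpha=\frac\Delta w,$$

$$\theta=\frac q\sigma,\quad \epsilon=1-\theta=\frac{2\rho\gamma}\sigma,\quad \kappa=\frac n{2\gamma},\quad \xi=2r\gamma,\quad \tau=\frac b\Gamma,$$

$$Y=\kappa+\theta,\quad U=\xi Y,\quad V=U-s,\quad L=-\mathcal D\ln w .$$

The lemmas give $0<s<1$, $0<\kappa\le1$, $\theta\le1$ and $4\tau\ge5w>0$. Both $s$ and $\zeta$ are $O(r^2)$. Equations (3.3) and (A1) become

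$$\frac{r\omega}\sigma=e+3\xi\theta-\epsilon w,\qquad \epsilon\kappa r\delta=\epsilon\Delta-\theta s+3\xi\theta(1-\kappa),\qquad \frac1\Gamma=9\xi+4\tau,\tag{A9}$$

$$\mathcal Ds=eV,\quad \mathcal D\xi=\xi(1+w),\quad \mathcal D\theta=\epsilon\Delta+\xi\theta(3-\theta),\quad \mathcal D(rn)=rn(2+rn-r\delta).$$

Together these give

$$\mathcal DV-V^2-V=2s+s^2+3sV+\xi\theta J,\qquad J=\xi(\kappa-2\theta)-\Delta-\kappa r\delta .\tag{A10}$$

Wherever $s\ge\xi$ we have $\mathcal Ds\le\xi<\mathcal D\xi$. Hence $s\le\xi$.

Now add $w$ times the first equality of (A4) to $r$ times (A5). Divide by $\sigma\Gamma w$ and use $-r^2\gamma''/\gamma=w(L+\zeta)$. The result is

$$\frac\epsilon\xi\,\mathcal G-7\theta(L+\zeta)+15\xi\theta+(1+\alpha)\Phi-9\xi\alpha=\alpha(4\tau-5w),\tag{A11}$$

where

$$\mathcal G=\mathcal DL-L^2-(1+2\zeta)L-2\zeta,\qquad \Phi=\kappa(3\xi+2r\delta-2\zeta).$$

On $[r_*,a]$, Lemma 3 gives $0\le r\delta\le3\xi\kappa$.

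**Lemma 4.** *We have $\Delta\ge0$, $\Gamma\le1/6$ and $4\tau\ge e+5w$.*

*Proof.* On $(0,r_*]$, $\epsilon\Delta=r^2z'/\sigma-\theta(3\xi-s)\ge0$.

Suppose $w/e$ has a maximum greater than one in $(r_*,a]$. There $\Delta<0$ and $-1<\alpha<0$. At an interior maximum, $L=V$ and $\mathcal DL\ge\mathcal DV$. By (A10),

$$\mathcal G\ge sU-2\Delta(1+V)+\xi\theta J\ge-\xi\theta(2\xi\theta+\kappa r\delta).$$

At $r=a$ we have instead $L\le V$ and $\epsilon=0$. In both cases $L+\zeta<U\le\xi(2-\epsilon)$. The first three terms of (A11) thus sum to more than $-\kappa r\delta$. Also

$$(1+\alpha)\Phi-9\xi\alpha\ge\kappa(3\xi+2r\delta-2s).$$

The left side of (A11) is then positive and the right side is not. Hence $\Delta\ge0$.

It follows that $N\ge\gamma\nu\ge\sigma\gamma'$. Equation (A8) improves to $\rho\beta'\ge q(6\beta-4)+\rho\gamma\beta(9\beta-4)$. So $\beta\le2/3$ and $\Gamma\le1/6$.

Finally let $\psi=\Gamma(e+5w-4\tau)$. By (A4) and $N\ge\sigma e\Gamma$,

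$$\rho\psi'\ge5q\psi+\rho e\Gamma\,(5\xi-U-\Delta)/r .$$

Where $\psi>0$ we have $6-9\xi\le4\tau<6-5\Delta$, so $U+\Delta<4\xi$. The comparison rule gives $\psi\le0$. ∎

**Lemma 5.** *The function $h'/r$ is nondecreasing, and $\theta\ge-\kappa/6$. Consequently*

$$\int_0^rh\,dr\le\tfrac13rh,\qquad V\ge s,\qquad \xi\ge\frac{2s}{2-s}.\tag{A12}$$

*Proof.* We have

$$\rho\,(h'/r)'=\rho m+2\rho z\gamma'+3rqm-(q-h)z' .\tag{A13}$$

Let $z\ge0$. Lemmas 1 and 2 give $h\ge r\max(0,\mu-\nu)$. Since $z\le\mu$, this implies $\mu(q-h)\le\nu q$. By Lemma 3, $(q-h)z'\le3rqm$, so (A13) is nonnegative.

In a dip, $\nu(0)=z(0)+2\rho(0)\Gamma(0)$ and $\Gamma\le1/6$ give $3\nu(0)<\rho(0)$. Both $m$ and $|z|$ decrease there. Hence

$$r^2m\le2(\nu(0)-\nu),\qquad r^2|z|\le\nu(0)-\nu .$$

The second bound follows from $\int_0^rr^2(m-2|z|)\,dr=r^3\dot z\ge0$ and Chebyshev's integral inequality. At a negative interior minimum of $y$, (A2) would give

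$$r^2\rho\ddot y<\dot z\,\big[18(\nu(0)-\nu)-3(2\rho-\nu)\big]\le0 .$$

Since $y\ge0$ at both ends of the dip, $2|z|\le m$ throughout. Thus $|\theta|\le\kappa e\Gamma\le\kappa/6$, and $\rho\gamma'\le\epsilon\nu/2<\nu$. The right side of (A13) is at least $m(\rho-3\nu(0))>0$.

Since $h'/r$ vanishes at $0$, we get $rh'\ge2h$. This gives the first bound in (A12). Written as $\xi(e\kappa+\theta)\ge2s$, it gives the other two. ∎

**Lemma 6.** *Define $t>0$ by $s=0.7\,t^2$. Then $\zeta\le t$.*

*Proof.* Otherwise $w/(1-t)$ has a minimum smaller than one on $\{0<t<1\}$. At that point $\zeta>t$ and $\alpha>\alpha_0$, where

$$\alpha_0=\frac{t(1-0.7t)}{1-t},\qquad p=\frac{e}{1.4\,t(1-t)},\qquad P=\min\Big\{p,\ \frac{p+t/s}2\Big\}.$$

At an interior minimum $L=pV$ and $\mathcal DL\le\mathcal D(pV)$. At $r=a$ we have $L\ge pV$ and $\epsilon=0$. Since $V\ge s$, both cases give $L+\zeta\ge PU$.

The quadratics $1-3.08t+2.38t^2$ and $3-7.88t+5.18t^2$ have no real roots. Hence $p>2.2$ and $P>2.1$. For $t\le0.65$ we also have $P>15/7$.

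*Minimum in the dip.* Equation (A4) reads

$$\frac\epsilon\xi(L+\zeta)=3\epsilon+\theta\,\frac{4\tau-5w}w-(1+\alpha)(3-2\kappa)\le2|\theta|+2\kappa-\alpha .$$

With $|\theta|\le\kappa/6$ this forces $\frac56P+\alpha_0\le\frac73$. But $(P,\alpha_0)$ is at least $(2.9,0)$ for $t\le\frac13$, at least $(2.35,0.38)$ for $\frac13\le t\le\frac12$, and at least $(2.1,0.65)$ for $t\ge\frac12$. Each case is a contradiction.

*Minimum with $\theta\ge0$.* Write $V=s(1+i)$ with $i\ge0$, so that $U=s(i+2)$. We use (A10), the relation $\mathcal D\ln p=(p-1-e/2s)V$, and $\xi\theta J\le U^2/12$. At an interior minimum they give

$$\mathcal G\le-\frac t{1-t}\Big[\frac{e^2}4i^2+e\big(\tfrac12+t-2s\big)i+\frac{e^2}4-2es+(1-t)(1+s)-\frac{es}{24}(i+2)^2\Big].$$

Comparing coefficients with $(i+2)^2$, and noting that $e\ge\frac12+t-2s$, we obtain $\mathcal G\le-CU^2$ with

$$C=\frac{\min\{e(\frac12+t-2s)-\frac16es,\ \Upsilon\}}{1.96\,t^3(1-t)},\qquad \Upsilon=\tfrac54-t-\tfrac76t^2-0.7t^3+1.18t^4 .$$

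The polynomial $\Upsilon$ decreases on $[0,1]$. The numerator of $C$ exceeds $0.44$ for $t\le\frac12$ and equals $\Upsilon$ for $t\ge\frac12$.

To bound $\Phi$, split $\kappa r\delta$ with the weights $\theta$, $\epsilon\kappa$ and $\epsilon(1-\kappa)$. Apply (A9) to the middle part and $r\delta\le3\xi\kappa$ to the others. This gives $\Phi\le\xi\Pi$, where

$$\Pi=9\theta\kappa+\epsilon\Pi_0,\qquad \Pi_0=3\kappa+6\kappa^2(1-\kappa)\le\min(4.5\kappa,\ 3.21).$$

The right side of (A11) is nonnegative, so

$$\Omega(\alpha,C,P)\equiv15\theta-7P\theta Y-\epsilon CY^2+\Pi-\alpha(9-\Pi)\ge0 .\tag{A14}$$

The function $\Omega$ is affine and nonincreasing in its three arguments. For $\alpha\le2/3$,

$$\Omega\big(\alpha,C,\tfrac{15}7\big)\le\epsilon\big[15\theta+(1+\alpha)\Pi_0-CY^2\big]-9\alpha ,\tag{A15}$$

which is negative if $\epsilon=0$. We now contradict (A14) in four ranges of $t$.

(a) Let $t\le0.5$, and replace $\alpha$ by the smaller number $t$. Use $1/\epsilon\ge\frac34+\frac94\theta$ and maximise over $Y$. Then (A15) is negative provided that

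$$27\,tC>\max\{15-20.25t,\ 4.5(1+t)\}^2 .$$

After multiplication by $t^2(1-t)$, the left side exceeds $6$ and the two squares are below $5.3$ and $5.7$.

(b) Let $0.5\le t\le0.6$. Then $\alpha\ge0.65$ and $C\ge1.3$. With these values and $Y^2\ge2Y-1$, the right side of (A15) divided by $\epsilon$ is at most

$$(12.4\,\theta-5.85/\epsilon)+(1.65\,\Pi_0-2.6\kappa)+1.3<-4.63+3.17+1.3<0 .$$

(c) Let $0.65\le t<1$, so that $\alpha_0>1$. First,

$$\Omega(1,0,2.1)\le11.88\,\theta-14.7\,\theta^2-2.58<0 .$$

Since $9-\Pi\ge5.79\,\epsilon\ge1.4\,\epsilon Y^2$, it suffices to have $C\ge-1.4(\alpha_0-1)$. This is the inequality

$$\Upsilon+2.744\,t^3(2t-1-0.7t^2)\ge0 .$$

Its left side is convex on $[0.65,1]$. At $t=0.8$ its value exceeds $0.041$ and its slope lies between $0.24$ and $0.25$. So it is positive.

(d) Let $0.6\le t\le0.65$. Then $(\alpha,C)$ is at least $(0.87,0.6)$. This point lies above the segment joining $(0.65,1.3)$ and $(1,0)$, and $\Omega<0$ at both ends by (b) and (c). ∎

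## Appendix B: Positivity of the Calibration

### 1. Fields attained by the lamella

Let $0<r\le a$. Since $s$ and $\gamma$ increase, (3.6) gives

$$0\le6c\le s,\qquad c'\ge0,\qquad c\le r\gamma s,\qquad s-6c\le2e .\tag{B1}$$

For the last bound, $V\le2\xi$ shows that $\psi=2e-s+6c$ obeys $\mathcal D\psi\ge-3\xi\psi$.

By Lemma 4, $4A\ge\Gamma(e+w)>0$. Since $\chi=\gamma\Delta$,

$$\frac{\chi^2}{4A}\le rh\,\frac\gamma\sigma\,H,\qquad H=\frac{\Delta^2}{s(e+w)} .$$

Let $W=(1-\rho)\gamma/\sigma=\Gamma(2e-\epsilon w+3\xi\theta)$, so that $\gamma/\sigma=W+\epsilon/2$. Lemma 4 and (A9) give $\max(W,\theta/3)\le\bar W$, where

$$\bar W=\begin{cases}\theta\,(6+5\Delta)/18+\epsilon\,(2e-w)/6,&0\le\epsilon\le1,\\ (2e-\epsilon w)/6,&1\le\epsilon\le7/6 .\end{cases}$$

By Lemma 6, $\Delta\le\min(t,1)-s<0.36$, so $\bar W\le4/9$. It follows that

$$g'-\gamma'=\nu-(1-\rho)\gamma'\ge(1-W)\nu>0 .$$

Next, (A12) and (B1) give

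$$R(r,0)\ge\tfrac23rh-2rqc-\rho c\ge rh\Big[\tfrac23-\tfrac13\max(\theta,0)-\tfrac12\epsilon\Big]>0 .$$

Put $Z=2qc+(1-\rho)c'$. Then $K_r(r,1)=h-Z$ and $-h/18\le Z\le\bar Wh$. Also

$$R(r,1)\ge\tfrac23rh-rZ-2\rho c^2,\qquad 2\rho c^2\le\tfrac16\epsilon s\,rh .$$

From $r/\sigma=(W+\epsilon/2)/\Gamma\ge2e+3\xi$ and (A12),

$$\frac hr\le\frac{s(2-s)}{4+2s^2}\le\min\Big(\frac s2,\ 0.184\Big).$$

In particular $rZ+(h-Z)^2/4$ increases with $Z$ on the range above, so it is at most $r\bar Wh+h^2/4$. Hence $\mathcal M>0$ follows from

$$T\equiv\bar W+\Big(\bar W+\frac\epsilon2\Big)H+\frac{\epsilon s}6+\frac h{4r}<\frac23 .\tag{B2}$$

At fixed $s$ and $h/r$, the quantity $T$ increases with $\Delta$ and is piecewise affine in $\epsilon$. It suffices to take $\Delta=\min(t,1)-s$ and to check $\epsilon=0$ and $1\le\epsilon\le7/6$. For $t\le1$,

$$H=\frac{(1-0.7t)^2}{1.4-0.7t-0.49t^2}<1 .$$

For $t\ge1$ we have $w=0$, $\Delta=e\le0.3$ and $H\le3/7$.

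For $\epsilon=0$ we claim that $(1+H)(6+5\Delta)/18\le0.62$, which gives $T\le0.666$. The claim is immediate for $t\ge1$. For $t\le1$, clearing denominators turns it into

$$0.015744+0.00528\,t+(t-0.4)^2(7.5516-7.35t)\ge0 .$$

For $1\le\epsilon\le7/6$ the last two terms of (B2) sum to at most $s/3$. So

$$6T\le2+2eH+\epsilon\,[(3-w)H-w].$$

This affine function of $\epsilon$ is below $4$ at $\epsilon=0$. At $\epsilon=7/6$ the same is immediate for $t\ge1$, and for $t\le1$ it is equivalent to

$$0.6+6.3t+1.05t^2-11.76t^3+4.116t^4>0 .$$

Divided by $t^3$, this polynomial decreases on $(0,1]$ to the value $0.306$. This proves (B2), and the Proposition for $r\le a$.

### 2. Larger fields

At $r=a$ we have $g=q=\sigma$, $\nu=\frac12-3g\gamma$ and $g\nu=Ba$. The ratio $\Lambda=g/\gamma$ equals $1/W\ge9/4$ there. For $r>a$ we define

$$g'=\nu\equiv\tfrac12-3g\gamma,\qquad h=g-r\nu,\qquad K_0'=h-2gc .$$

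The functions $\gamma$ and $c$ are chosen below so that $0\le\gamma'\le\min(\nu,b,\gamma/r)$. Then $\nu$ is positive and decreasing, $h'=3r(\gamma\nu+g\gamma')$, and $g/r$ decreases. Hence $g\nu\le Br$, and

$$\Sigma=A\phi^4+\tfrac12(Br^2-2E-g^2)\ge A\phi^4,\qquad X=\chi\phi^3 .$$

We also have $h\le r/3$. To see this, keep the definitions of $s,e,w,\xi$ with $\sigma=g$. Then $\mathcal Ds=\frac32\xi(e+w)-es$, which is at most $\mathcal D\xi$ wherever $s\ge\xi$. So $s\le\xi$ persists, and $h/r=s/(2e+3\xi)\le1/3$.

From now on $s,e,w,\Delta,\xi,\tau$ denote values at $a^-$. By (B2), $\mathcal M(a^+)>0$ provided that $0\le c'(a^+)\le c'(a^-)$ and that

$$I=\frac1{a\gamma}\Big(ac'+\frac{\chi^2}{4A}\Big)$$

does not jump upward at $a$. On the left of $a$,

$$I(a^-)=s-6c+\frac{\Delta^2}{4(\tau-w)}\ge\max(0,\,1-6c-\tau).\tag{B3}$$

**Case 1: $2\tau\ge1-6c(a)$.** Keep $c$ constant and solve

$$\gamma'=\min\{\nu,\ \tilde\Gamma,\ 2b-\tilde\Gamma\},\qquad \tilde\Gamma=(1-6c)\gamma/r .$$

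Here $\nu$ stays positive because $\nu'\ge-3(\gamma+g)\nu$. The entry $2b-\tilde\Gamma$ stays nonnegative because it increases whenever it vanishes. We have $\chi=r(\tilde\Gamma-\gamma')=2rA\vartheta$ with $0\le\vartheta\le1$.

At $a$, (A4) gives $4\tau\le5w+3e\le8e$, so $b\le2\nu/\Lambda<\nu$. The first entry of the minimum is therefore inactive at $a^+$, and $I(a^+)$ equals the right side of (B3).

One has $0<\vartheta<1$ only where $\gamma'=\nu$, and there $\gamma''=-3(\gamma+g)\gamma'$. Hence, almost everywhere,

$$\Big(\frac{\chi^2}{4A}\Big)'\le r^2\big[9\vartheta^2\gamma\gamma'-\vartheta(1-\vartheta)\gamma''\big]\le r^2\gamma\gamma'\max\big\{9,\ \tfrac32(1+\Lambda)\big\}.\tag{B4}$$

By (B1) and (A12), $c/(a\gamma(a))\le\min\{s,(2-s)/6\}\le2/7$. So $K_0''\ge r\gamma(\frac{17}7\nu+3\Lambda\gamma')$. Since $K_0'\le r/3$, the other terms of $\mathcal M$ have derivative

$$\big(r-\tfrac12K_0'\big)K_0''\ge\tfrac56r^2\gamma\big(\tfrac{17}7\nu+3\Lambda\gamma'\big).\tag{B5}$$

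If $\Lambda\ge3$, then (B5) dominates (B4) because $\nu\ge\gamma'$. If $\Lambda\le3$, then $\nu=2b+3\gamma^2(3-\Lambda)\ge2\gamma'$. Thus $g-2\gamma$ does not decrease there, so $\Lambda>2$. Again (B5) dominates, since $\frac56(\frac{34}7+6)>9$.

Therefore $\mathcal M$ is nondecreasing. So is $R(r,0)$, which starts from at least $\frac23ah-2agc\ge\frac13ah$.

**Case 2: $2\tau<1-6c(a)$.** Keep $\gamma$ constant and solve

$$c'+6\gamma c=\gamma s_1,\qquad s_1=\min(s,\,1-2\tau).$$

Then $A=b$ and $\chi=\gamma(1-s_1)$ are constant, and $I(a^+)=s_1-6c+(1-s_1)^2/(4\tau)$. If $s_1=1-2\tau$, this equals $1-6c-\tau$. If $s_1=s$, then $e\ge2\tau$, which implies $e^2/\tau\le(e-w)^2/(\tau-w)$. In either case $I(a^+)\le I(a^-)$.

By (B1), $0\le c'(a^+)\le2e\gamma\le\frac89a\nu(a)$. Since $c'$ decays at the rate $6\gamma$ and $\nu$ at the rate $3\gamma$, the bound $c'\le\frac89a\nu$ persists. Also $6c\le s_1$ and $g-3\gamma\le2\tau/(3a)$. Therefore

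$$K_{rr}(r,1)=(3r\gamma-2c)\nu-2(g-3\gamma)c'\ge\nu\big[\tfrac32\xi-\tfrac13s_1-\tfrac{16}{27}(1-s_1)\big],$$

and $4cc'\le\frac{16}{27}s_1a\nu$. We have $\mathcal M'=(r-\frac12K_r)K_{rr}-4cc'$ with $K_r\le r/3$. So $\mathcal M$ and $R(r,1)$ are nondecreasing provided that

$$\tfrac32\xi\ge\tfrac{16}{27}+\tfrac{61}{135}s_1 .$$

From $9\xi+4\tau\ge6$ we get $\frac32\xi\ge(2+s_1)/3$, which suffices for $s_1\le0.6$. For $s_1\ge0.6$ the bound $\xi\ge s_1$ suffices.

It remains to check $R(r,0)$. Since $R(a^+,1)\ge\frac29ah(a)\ge\xi s/4$,

$$R(r,0)=R(r,1)+rc'-c+2c^2\ge\frac{\xi s}4-\frac{s_1(3-s_1)}{18}.$$

If $s\ge0.448$, this is positive by (A12), because $9s>(2-s)(3-s)$. If $s<0.448$, Lemma 6 gives $w\ge1/5$, and Lemma 4 then gives $s_1\le s/2$. As $\xi\ge4/9$, the right side is at least $s/9-s/12>0$.

This completes the proof of the Proposition. ∎
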